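\documentclass{article}
\usepackage[a4paper, margin=1.2in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumitem}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\eps}{\varepsilon}
\newcommand{\Oe}{O_\eps}
\newcommand{\plog}{\mathrm{polylog}\,n}

\title{A Polynomial-Time Approximation Scheme for Capacitated Vehicle Routing in Planar Graphs with Arbitrary Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\sc Capacitated Vehicle Routing} asks for depot tours of minimum total length that cover a set of clients, with at most $Q$ clients on each tour. We give a randomized polynomial-time approximation scheme for this problem in edge-weighted planar graphs. The capacity $Q$ is part of the input and is never exceeded. Earlier polynomial-time schemes for planar graphs required $Q$ to be bounded, and the best scheme for arbitrary $Q$ took quasi-polynomial time. Trees and the Euclidean plane are both special cases of our result.
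\end{abstract}

\section{Intro}

Deliveries are made on road networks, by vehicles that can carry only so much. Planar graphs are a standard model of such networks, and the following problem is the standard model of the deliveries.

An instance of {\sc Capacitated Vehicle Routing} consists of a graph $G=(V,E)$ with edge lengths $l(e)\geq 0$, a \emph{depot} $r\in V$, a list of \emph{clients} located at vertices, and an integer \emph{capacity} $Q$. A \emph{tour} is a closed walk through $r$ that \emph{covers} at most $Q$ of the clients it visits. The goal is to cover every client by tours of minimum total length.

Clients may share a vertex, so this formulation includes \emph{splittable} demands written in unary. We do not treat \emph{unsplittable} demands, for which ratios below $1.5$ are NP-hard even in trees~\cite{golden}.

In general metrics the problem is APX-hard~\cite{asano1997}, which raises the question of which graph classes admit a polynomial-time approximation scheme (PTAS). For trees, the ratio was lowered from $1.5$~\cite{hamaguchi} to $(\sqrt{41}-1)/4$~\cite{asano} and then by Becker to $4/3$~\cite{becker}, before Mathieu and Zhou found a PTAS~\cite{mz}. For planar graphs, Becker, Klein, and Schild gave a PTAS when $Q$ is a constant~\cite{bks}, and Cohen-Addad, Le, Pilipczuk, and Pilipczuk gave a quasi-polynomial-time scheme (QPTAS) for arbitrary $Q$~\cite{clpp}. Whether there is a PTAS for arbitrary $Q$ was left open. We show that there is.

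\begin{theorem}\label{thm:main}
For every $\eps>0$, there is a randomized polynomial-time algorithm for {\sc Capacitated Vehicle Routing} in planar graphs, with $Q$ part of the input, that always returns a feasible solution and has expected cost at most $1+\eps$ times the optimum.
\end{theorem}

\subsection{Related Work}

In general metrics, the tour partitioning of Haimovich and Rinnooy Kan~\cite{haimovich} has ratio $\alpha+1$, where $\alpha$ is the ratio available for the {\sc Traveling Salesman Problem}. Blauth, Traub, and Vygen~\cite{btv} improved this by a small constant.

For trees, the PTAS of~\cite{mz} was preceded by a scheme of Becker and Paul that exceeds the capacity by a factor $1+\eps$~\cite{bp}. Jayaprakash and Salavatipour~\cite{js} gave a QPTAS for bounded treewidth, bounded doubling dimension, and bounded highway dimension.

For the Euclidean plane, Das and Mathieu~\cite{das} gave a QPTAS, and Sitters~\cite{sitters} reduced the running time to $n^{O(\log\log n)}$ through an uncapacitated problem of covering points by a given number of paths. Friggstad, Grandoni, Mousavi, Ren, and Salavatipour~\cite{fgmrs} recently obtained a Euclidean PTAS. Drawing all segments between a set of points in the plane gives a planar graph with the same distances, so Theorem~\ref{thm:main} applies to the Euclidean plane.

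For planar graphs, the first scheme was a QPTAS for polylogarithmic $Q$~\cite{bksa}, and the PTAS of~\cite{bks} for constant $Q$ was made efficient in~\cite{cfkl}. The QPTAS of~\cite{clpp}, which also covers minor-free graphs, embeds the graph into one of polylogarithmic treewidth and applies~\cite{js}. Le~\cite{le} recently lowered the treewidth for planar graphs to $O(\log n/\eps)$. This does not by itself give a PTAS, since the algorithm of~\cite{js} is quasi-polynomial already for constant treewidth.

\subsection{Techniques}

A dynamic program that cuts a planar graph needs about $\log n$ portals on each cut, so it can afford only a constant number of bits per portal. Two kinds of information do not fit in this space: how many vehicles pass each portal, and how much each vehicle has already collected.

We handle the first with \emph{chain cuts}. As in the stochastic balanced cuts of Le~\cite{le}, $O(k)$ portals give expected distortion $1+O(1/k)$, and like Le we obtain the distribution by multiplicative weights. The new property is that the portals form a sequence in which neighbors are close and have comparable precision. Traffic can then be shifted along the sequence until each count takes a constant number of bits on average. This yields a PTAS for covering clients by a constant number of families of paths, a generalization of the problem in~\cite{sitters}.

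For the second, we build a coarser decomposition with only $(\log\log n)^{O(1)}$ portals per cut. It removes random neighborhoods of shortest paths, in the spirit of Abraham et al.~\cite{aggnt}, but the neighborhoods taper toward the part already removed. On this decomposition loads are stored approximately. Exact loads are stored only at a constant number of \emph{hubs} per cut. The hubs come from the metric weak coloring numbers of Bourneuf and Pilipczuk~\cite{bourneuf}, and the loads at a hub are rounded by linear grouping~\cite{fl}, as in~\cite{js,mz}.

The dynamic program returns a \emph{plan}, whose tours respect the capacity only approximately and only on average. However, the plan reserves enough exact capacity at every hub. Two linear programs then remove all overload, and their basic solutions move few enough segments between vehicles that the repair is cheap.

\section{Preliminaries}

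Let $n$ be the size of the input and $OPT$ the optimal cost. We assume that $G$ is connected, that lengths are positive, and that $Q\leq n$. We regard edges as intervals and write $d(u,v)$ for the distance between points of $G$. The \emph{load} of a walk is the number of clients it covers.

Fix $\eps$ so that $b=1/\eps$ is an integer and $b\geq 10$. It suffices to reach ratio $1+O(\eps)$ when $n$ is large in terms of $\eps$. Constants in $O(\cdot)$ are absolute, and those in $\Oe(\cdot)$ may depend on $\eps$. We write $\plog$ for any bound $(\log n)^{\Oe(1)}$ and $\kappa$ for any bound $(\log\log n)^{\Oe(1)}$. Thus $2^\kappa=\Oe(n)$. Each continuous random choice below selects among polynomially many outcomes and can be simulated with negligible error.

\subsection{Bounded Distances}

Set
$$\delta=e^{-1/\eps}/2,\qquad \lambda=\eps^2\delta,\qquad \rho=\eps\lambda,\qquad J=\lceil 1/\rho\rceil .$$
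The following reduction is standard (see~\cite{bks,mz}).

\begin{lemma}\label{lem:bounded}
At the loss of a factor $1+2\eps$, we may assume that every point of $G$ is within distance $1$ of $r$, every client is at distance at least $\delta$ from $r$, and every edge has length at most $\rho$.
\end{lemma}
\begin{proof}
Choose $u\in[0,1)$ uniformly, and divide the clients into bands by their distance from $r$, using the thresholds $e^{(j+u)/\eps}$ for $j\in\mathbb Z$. Cut the optimal tours wherever they cross a threshold, and join both loose ends to $r$. Thresholds have density $\eps/x$ at distance $x$, where a cut costs $2x$. So the optima of the bands sum to at most $(1+2\eps)OPT$ in expectation, and we can solve each band separately.

For a band with outer radius $D$, keep only shortest paths among its clients and $r$. These stay within $2D$ of $r$. Scale by $1/(2D)$ and subdivide the edges.
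\end{proof}

An optimal solution now has at most $OPT/\delta$ tours, and $OPT\leq 2n$.

\subsection{Known Tools}

Given an ordered partition of $V$, we say that a part $A$ is \emph{reachable} from a vertex $v$ if some path of length at most $3\lambda$ leads from $v$ to $A$ and meets no part earlier than $A$. The first tool is the planar case of the bound on metric weak coloring numbers.

\begin{lemma}[\cite{bourneuf}]\label{lem:wcol}
One can compute in polynomial time an ordered partition of $V$ into parts of diameter at most $\rho$ such that $\Oe(1)$ parts are reachable from each vertex.
\end{lemma}

\begin{lemma}[\cite{lt}]\label{lem:lt}
Given a vertex-weighted planar graph with a rooted spanning tree, one can find in polynomial time two root paths whose removal leaves no component with more than $2/3$ of the weight.
\end{lemma}

\begin{lemma}[\cite{bckn}]\label{lem:rank}
Given a family $\mathcal A$ of partitions of a set $U$, each with a cost, one can find in time $2^{O(|U|)}$ times a polynomial a subfamily $\mathcal A'$ of size at most $2^{|U|}$ with the following property. For every partition $q$ of $U$, the least cost of a member whose join with $q$ is $\{U\}$ is the same in $\mathcal A'$ as in $\mathcal A$.
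\end{lemma}

We also use two elementary facts. Pairwise intersecting subtrees of a tree have a common node. A cyclic sequence on $j$ symbols that is \emph{noncrossing}, meaning that it has no subsequence $abab$, has at most $2j$ maximal runs, and at most two if $j\leq 2$.

\section{Algorithm}

The algorithm samples a \emph{layout}, finds a cheap \emph{plan} on it by dynamic programming, and converts the plan into tours.

\subsection{Layouts}

A \emph{layout} is a rooted binary tree of depth $O(\log^2 n)$ with the following data.
\begin{itemize}
\item Each node $x$ has a \emph{bag} $B(x)$ of at most $\kappa$ \emph{terminals}. A terminal is a named point of $G$, and the nodes whose bags contain it form a subtree.
\item Some terminals are \emph{hubs}. Each bag contains $\Oe(1)$ hubs.
\item Each node $x$ owns at most $\kappa$ \emph{cells}. A cell consists of some clients and $\Oe(1)$ terminals of $B(x)$. Every client is in exactly one cell.
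\end{itemize}

Let $t\in B(x)$ be a hub. A \emph{piece} with \emph{label} $t$, in a cell owned by $x$, is a walk in $G$ between two (possibly equal) terminals of the cell. It may cover only clients of that cell within distance $3\lambda$ of $t$. A \emph{leg} is a walk between two (possibly equal) hubs that share a bag and are at distance at most $3\lambda$. One of its ends is its label, and it must be a concatenation of pieces with that label.

\begin{lemma}\label{lem:layout}
One can sample in polynomial time a layout for which there is a feasible solution of the following form. Each tour goes from $r$ to a hub, follows at most $J$ legs that cover its clients, and returns to $r$. There are polynomially many legs, each with at most $\plog$ pieces. In expectation, the solution has cost $(1+O(\eps))OPT$, has $O(OPT/\lambda)$ legs, and has $O(OPT/\delta)$ tours.
\end{lemma}

We also need larger bags. The \emph{rank} of a node is the exponent of the largest power of two dividing its depth, and is infinite at the root. A node $x$ \emph{sees} itself and each ancestor $a$ whose rank exceeds that of all nodes strictly between $a$ and $x$. Let $B^*(x)$ be the union of the bags of the nodes that $x$ sees. There are $O(\log\log n)$ such nodes, so $|B^*(x)|\leq\kappa$. If $x$ sees $a$ then so does every node between them, so the enlarged bags containing a given terminal again form a subtree.

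\subsection{Plans}

Plans use parameters $H\leq\kappa$ and $\gamma\geq 1/\kappa$, fixed in Section~\ref{sec:plans}. A \emph{value} is $0$ or a power of $1+\gamma$ in $[1,2n]$. A plan manipulates \emph{objects}, which stand for walks. The \emph{type} of an object lists a hub $t$ (its label), two terminals $p,q$ (its ends), a \emph{round} in $\{0,\dots,2H+1\}$, and a value, which stands for the load. The type is \emph{available} at $x$ if $t,p,q\in B^*(x)$.

A \emph{plan} chooses for each hub $t$ a set of $\Oe(1)$ \emph{checkpoints} $(t,i,a)$, with integers $0\leq i\leq J$ and $0\leq a\leq Q$. A checkpoint stands for being at $t$ after $i$ legs, with $a$ units of capacity spent. At each node $x$ the plan performs a multiset of the following operations, using only types available at $x$.

\begin{itemize}
\item {\bf Slot}: For a cell owned by $x$, produce an object of round $0$ whose ends are terminals of the cell and whose label is in $B(x)$.
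\item {\bf Join}: Consume at most three objects and produce one. All have the same label. The output has a later round than each input, and its value is at least the sum of theirs. The length of the join is the least total length of shortest paths needed to string the inputs into a walk between the ends of the output.
\item {\bf Move}: Consume an object and produce one of the same type at a neighboring node where that type is available.
\item {\bf Step}: Go from a checkpoint $(t_1,i,a_1)$ to a checkpoint $(t_2,i+1,a_2)$, where $t_1,t_2\in B(x)$, $d(t_1,t_2)\leq3\lambda$, and $a_2\geq a_1$. The step has label $t_1$ or $t_2$ and \emph{credit} $a_2-a_1$. Either it is \emph{empty} and has length $d(t_1,t_2)$, or it consumes an object with the same label, ends $t_1,t_2$, and value at most $1+\eps^2$ times the credit.
\end{itemize}

The slots with the same cell, label, and ends form a \emph{class}. Sort the $N$ slots of a class by nonincreasing value. If $N<b^2$, each slot is a \emph{group} by itself. Otherwise let $g=b\lfloor N/b^2\rfloor$, and cut the list into a first group of between $g$ and $2g-1$ slots followed by groups of exactly $g$ slots. A cell has $\Oe(1)$ groups.

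The plan also contains a \emph{cover} of each cell. For each group, the cover has as many pieces as the group has slots, with the same label and ends. Their total load is at most the total value of the group. Every client of the cell is covered exactly once. Finally, for each hub $t$ we require that
\begin{equation}\label{eq:credit}
\text{total credit of steps labeled $t$}\ \geq\ \text{total load of pieces labeled $t$}.
\end{equation}

The \emph{imbalance} of a checkpoint is the absolute difference between the numbers of steps entering and leaving it. The imbalance of a type at a node is the absolute difference between the numbers of such objects produced and consumed there. The \emph{length} of a plan is the total length of its pieces, joins, and empty steps, plus $d(r,t)$ for each unit of imbalance at a checkpoint of $t$. Its \emph{fee} is
$$\eps\delta\cdot(\text{total checkpoint imbalance})+\eps\lambda\cdot(\text{number of steps})+(\text{total type imbalance}).$$

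A plan is \emph{compact} if it has polynomially many operations and, at each node, the operations other than empty steps are of at most $\kappa$ distinct kinds, each with a multiplicity that has at most $\kappa$ significant binary digits. The implicit bounds here, and on the number of checkpoints, are those given by the proof of the next lemma.

\begin{lemma}\label{lem:exists}
The layout of Lemma~\ref{lem:layout} has a compact plan of expected length $(1+O(\eps))OPT$ and expected fee $O(\eps)OPT$.
\end{lemma}

\begin{lemma}\label{lem:realize}
For an absolute constant $C_1$, every compact plan can be converted in polynomial time into a feasible solution of cost at most $(1+6\eps)\cdot\mathrm{length}+C_1\cdot\mathrm{fee}$.
\end{lemma}

\begin{lemma}\label{lem:cover}
Suppose we are given a cell, polynomially many slots in it, and a prescribed total load for each group. If a cover with these loads exists, a randomized polynomial-time algorithm finds one, of expected length at most $1+\eps$ times the minimum.
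\end{lemma}

Define the \emph{cost} of a plan to be $\mathrm{length}+C_1\cdot\mathrm{fee}$.

\begin{lemma}\label{lem:dp}
Given a layout that has a compact plan, one can find in polynomial time a compact plan of expected cost at most $1+\eps$ times the minimum.
\end{lemma}
\begin{proof}
Process the tree bottom-up. The state of the edge above $x$ records the moves across it. For each hub in both bags of the edge, it also records the checkpoints, the net number of steps in the subtree of $x$ that leave each checkpoint, and the contribution of that subtree to each side of~\eqref{eq:credit}. The hub data consists of $\Oe(1)$ polynomially bounded integers.

Once the checkpoints of the hubs in $B(x)$ are fixed, an operation at $x$ is described by $\kappa$ bits. So is a multiplicity with $\kappa$ significant digits. There are $\Oe(1)$ kinds of empty steps. Hence there are $2^\kappa n^{\Oe(1)}=n^{\Oe(1)}$ choices for the checkpoints and operations at $x$ and the states of its three edges. We try all consistent choices.

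For each choice, apply Lemma~\ref{lem:cover} to each cell of $x$ and each of its polynomially many vectors of group loads. Combine the cells one at a time in a table indexed by the total load of each label. Type imbalances are paid at $x$. At the topmost node whose bag contains a hub, we check~\eqref{eq:credit} for it and pay its checkpoint imbalances.

One candidate is an optimal compact plan with each cover replaced by the computed cover with the same group loads. Its expected cost is at most $1+\eps$ times the minimum.
\end{proof}

These lemmas combine to give the main result.

\setcounter{theorem}{0}
\begin{theorem}
For every $\eps>0$, there is a randomized polynomial-time algorithm for {\sc Capacitated Vehicle Routing} in planar graphs, with $Q$ part of the input, that always returns a feasible solution and has expected cost at most $1+\eps$ times the optimum.
\end{theorem}
\begin{proof}
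Apply Lemma~\ref{lem:bounded} and sample a layout. By Lemmas~\ref{lem:exists} and~\ref{lem:dp}, we find a compact plan of expected cost $(1+O(\eps))OPT$. Lemma~\ref{lem:realize} turns it into a feasible solution and loses a factor $1+6\eps$. Rescaling $\eps$ gives the stated ratio.
\end{proof}

Section~\ref{sec:chain} constructs chain cuts. We use them to prove Lemma~\ref{lem:cover} in Section~\ref{sec:cover} and Lemma~\ref{lem:layout} in Section~\ref{sec:layout}. Lemmas~\ref{lem:exists} and~\ref{lem:realize} are proved in Section~\ref{sec:plans}.

\section{Chain Cuts}\label{sec:chain}

\begin{lemma}\label{lem:chain}
There is an absolute constant $C\geq1$ with the following property. Let $P$ be a set of weighted points located at vertices of a connected planar graph $G$, and let $k\geq1$ be an integer. In time polynomial in the input and $k$, one can sample a partition of $P$ into two sides, together with points $p_1,\dots,p_s$ of $G$ (\emph{portals}) and radii $R_1,\dots,R_s$, where $s\leq Ck$, such that:
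\begin{enumerate}[label=(\alph*)]
\item Each side weighs at most $0.9$ times the total weight plus the largest weight of a point.
\item Each separated pair $u,v$ is assigned a portal $p_j$ with $d(u,p_j)+d(p_j,v)\leq d(u,v)+2R_j$. For every fixed pair, the expectation of this $R_j$, taken as $0$ if the pair is not separated, is at most $C\,d(u,v)/k$.
\item For $j<s$ we have $d(p_j,p_{j+1})\leq CR_j$ and $0<R_j/C\leq R_{j+1}\leq CR_j$.
\end{enumerate}
\end{lemma}

Scale the total weight to $1$ and let $\pi(v)$ be the weight at vertex $v$. If $\pi(v)>1/10$, let one side be a minimal set of points at $v$ of weight at least $1/10$, and use $v$ as the only portal, with radius $0$. So assume $\pi(v)\leq1/10$ for all $v$. We may also assume that $k$ exceeds a large constant.

A \emph{cut} is a two-coloring of $V$ with $O(k)$ portals satisfying (a) and (c), in which each bichromatic edge $e$ is assigned a portal $p_j$ within distance $R_j$ of some point of $e$. Put $c(e)=R_j$ for such an edge and $c(e)=0$ otherwise. We will show how to compute, for any \emph{traffic} $w\geq0$ with $\sum_e w(e)l(e)=1$, a cut with
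\begin{equation}\label{eq:traffic}
\textstyle\sum_e w(e)c(e)=O(1/k).
\end{equation}

\subsection{Sites and Contours}

Let $\mu=1/k^2$. Subdivide every edge into $k^2$ equal parts with the same traffic, so that $w(e)l(e)\leq\mu$. Triangulate the result, giving each new edge traffic zero and length equal to the distance between its ends. It suffices to find a cut of this graph whose portals are vertices. We keep the name $G$, embed it in the sphere, and write $w(x)$ for the traffic at an interior point $x$ of an edge.

The \emph{mass} of a vertex $v$ is $\pi(v)+\sum_{e\ni v}w(e)l(e)$. The total mass is $3$. Let $a(v)$ be the least radius at which the ball around $v$ contains mass at least $\mu$. In order of increasing $a(v)$, make $v$ a \emph{site} if this ball shares no vertex with the ball of an earlier site. The set $S$ of sites has size at most $3k^2$, and $d(v,S)\leq2a(v)$ for all $v$.

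Let $y(x)=d(x,S)$. For every point $x\notin S$,
\begin{equation}\label{eq:light}
\text{the vertices within distance $y(x)/6$ of $x$ have total mass less than $\mu$.}
\end{equation}
Otherwise one of them has $a(v)\leq y(x)/3$, which gives $y(x)\leq 5y(x)/6$.

Choose an integer $i_0$ such that $2^{i_0+2}$ is less than every edge length and less than $\mu/\sum_e w(e)$. For each $i\geq i_0$, until $2^i$ exceeds the maximum of $y$, choose a \emph{level} $z_i\in(2^i,2^{i+1})$ that is neither the value of $y$ at a vertex nor its maximum on an edge. Points with $y(x)=z_i$ are \emph{crossings}. Since $y$ has slope $\pm1$, averaging lets us choose $z_i$ so that $\sum_{y(x)=z_i}w(x)z_i$ is at most twice the integral of $w$ over $\{2^i<y<2^{i+1}\}$. Hence
\begin{equation}\label{eq:cross}
\textstyle\sum_{\text{crossings }x}w(x)y(x)\leq2 .
\end{equation}

The function $y$ is concave on each edge. So the set $K_i=\{x\in G:y(x)\leq z_i\}$ either contains the whole boundary of a triangle or meets it in at most three arcs, each of length at most $6z_i$. Join the two ends of each such arc by a \emph{chord} inside the triangle. Arcs of different levels are nested or disjoint, so the chords can be drawn without intersections. Every crossing lies on two chords. The chords therefore form disjoint simple closed curves, which we call \emph{contours}. Those of level $z_i$ bound a thickening of $K_i$, and those of level $z_{i_0}$ bound one small disc around each site.

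Let $S_{i_0}=S$, and let $S_i$ be a maximal subset of $S_{i-1}$ with pairwise distances greater than $2^{i-1}$. Every site is within $2^i<z_i$ of $S_i$, by a path that lies in $K_i$. Give each point of $K_i$ as its \emph{owner} the nearest point of $S_i$, measured inside $K_i$, with ties broken in a fixed order. The points with a given owner form a connected set and lie within $2z_i$ of it.

The \emph{size} of a chord $xx'$ is
$$\min\{1,w(x)y(x)/\mu\}+\min\{1,w(x')y(x')/\mu\},$$
plus $1$ if $x$ and $x'$ have different owners. A contour is \emph{small} if its chords have total size at most $4$, and \emph{large} otherwise. The contours of level $z_{i_0}$ are small.

\begin{lemma}\label{lem:contours}
The large contours have total size $O(k^2)$.
\end{lemma}
\begin{proof}
By~\eqref{eq:cross}, the traffic terms sum to at most $4k^2$. Along a contour the owners form a noncrossing sequence, because their sets are disjoint, connected, and on one side of it. A large contour with at most two owners thus has at most two changes of owner, and these are outweighed by its traffic terms.

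Now consider a component of $K_i$ with $c\geq3$ owners. Its contours bound disjoint discs outside it, so the bipartite incidence graph of its owners and contours is planar. By Euler's formula, the contours with at least three owners have at most $6c$ incidences, and so at most $12c$ changes of owner.

Let $c_i$ be the total number of owners in such components of $K_i$. Each has another point of $S_i$ within distance $4z_i<2^{i+3}$. Points of $S_{i+5}$ are more than $2^{i+4}$ apart. So for the owners that survive in $S_{i+5}$, these nearby points are distinct and do not survive. Hence $c_i\leq2(|S_i|-|S_{i+5}|)$, and $\sum_i c_i\leq10|S|$.
\end{proof}

\subsection{A Balanced Cycle}

Form a plane graph $G'$ by subdividing $G$ at the crossings, adding the chords, and erasing the interior of the disc around each site. Let $\bar y(x)$ be the largest level that is at most $y(x)$, or $z_{i_0}$ if there is none. The \emph{scaled length} of a path in $G$ is $\int dx/\bar y(x)$. An edge of $G'$ that comes from $G$ has size equal to its scaled length, plus $1$ if it ends at a crossing. In this subsection, distances in $G'$ are measured by size.

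An edge that comes from $G$ lies between two consecutive levels, whose ratio is less than $4$, so its size is at most $7$. Each face of $G'$ is a site disc or a part of a triangle between two consecutive levels. Each face is therefore bounded by a simple cycle of size at most an absolute constant $C_0$.

Move the weight $\pi$ of each site to its disc, and that of each other vertex to an incident face. By~\eqref{eq:light}, no face weighs more than $1/10$. The next proof adapts the cycle-shrinking argument of Alon, Seymour, and Thomas~\cite{ast}.

\begin{lemma}\label{lem:cycle}
One can find in polynomial time a simple cycle $\mathcal C$ in $G'$ of size $O(k)$ whose inside has weight between $1/3$ and $2/3$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be a large constant multiple of $k$. Start with the boundary of a face, taking all other faces as its inside. While the inside weighs more than $2/3$, we split it by a path into two cycles of size at most $\Lambda$ and keep the heavier one. The number of inside faces drops each time, so it is enough to show that such a path exists.

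If $\mathcal C$ has size at most $\Lambda-C_0$, use part of the boundary of an inside face that shares an edge with $\mathcal C$. If two vertices of $\mathcal C$ are closer through the inside than along $\mathcal C$, then some such shortcut meets $\mathcal C$ only at its ends, and we use it. We show that one of these cases must occur.

Suppose not. Divide $\mathcal C$ into consecutive arcs $A_1,\dots,A_4$, each of size at least $\Lambda/5$. For $j=1,2$, let $g_j$ be the distance to $A_j$ within the closed inside. There is no shortcut, so $g_j\geq\Lambda/5$ on $A_{j+2}$. Among the small contours strictly inside $\mathcal C$, call the outermost ones \emph{islands}. Discard what lies strictly inside the islands, and extend $g_1,g_2$ continuously over the remaining edges, the remaining faces, and the islands, staying in each case within the range of the boundary values.

By the Poincar\'e--Miranda theorem, $(g_1,g_2)$ takes every value in $[0,\Lambda/5]^2$. Apply this to a grid of values with large constant spacing, away from the boundary of the square. Faces and islands have perimeter $O(1)$. We obtain $\Omega(\Lambda^2)$ vertices, none strictly inside an island, at distance more than $20$ from each other and from $\mathcal C$.

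Let $x$ be one of them. We claim that $x$ is within distance $5$ of a large contour or of an island that encloses a site. This is clear if $y(x)=z_{i_0}$. Otherwise follow a shortest path of $G$ from $x$ to $S$ until the first crossing $x'$ with $y(x')<y(x)$. This subpath has size at most $5$. If the contour of $x'$ is large, we are done. If it is small, it lies strictly inside $\mathcal C$, so it is an island or is enclosed by one. The path enters that island at $x$ or at $x'$. As $y$ strictly decreases along the path, it never leaves again, and the island encloses a site. This proves the claim.

At most $|S|$ islands enclose a site, and each is within distance $5$ of at most one of our vertices. By Lemma~\ref{lem:contours}, the large contours are within distance $5$ of $O(k^2)$ of them. So $\Lambda^2=O(k^2)$, which is false if $\Lambda/k$ is large enough.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:chain}}

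Divide $\mathcal C$ into $O(k)$ consecutive subpaths, each a single edge or of size less than $1$. A subpath of size less than $1$ consists either of chords with one owner or of edges of $G$ with no crossing. Let $x_j$ be the first vertex of the $j$th subpath. In every case, each point of $G$ on that subpath has $y=\Theta(y(x_j))$ and is at distance $O(y(x_j))$ from $x_j$ in $G$. Let $p_j$ be the site nearest to $x_j$, and let $R_j$ be a large constant times $y(x_j)$. Consecutive subpaths share a vertex, so (c) holds.

Let $\Gamma$ consist of the edges of $\mathcal C$ that come from $G$ and the crossings $x$ on $\mathcal C$ with $w(x)y(x)\geq\mu$. Unless $\Gamma=\mathcal C$, each component of $\Gamma$ contributes at least $1$ to the size of $\mathcal C$. So $\Gamma$ has $O(k)$ components, and its scaled length is $O(k)$.

Let $\Gamma_\tau$ be the set of points of $G$ within scaled distance $\tau$ of $\Gamma$. Then $\Gamma_{1/20}$ is covered by $O(k)$ balls of scaled radius $1/10$ centered in $\Gamma$. A path of length $y(x)/6$ from $x\in\Gamma$ has scaled length at least $1/7$, so~\eqref{eq:light} applies to each ball. An edge meeting a ball has an end in it or contains its center. Therefore $\Gamma_{1/20}$ has weight $O(k\mu)=O(1/k)$, and the integral of $w$ over it is $O(1/k)$. By averaging, we can choose $\tau\in(0,1/20)$ such that no vertex is at scaled distance exactly $\tau$ from $\Gamma$, and the points at that distance satisfy
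$$\textstyle\sum_x w(x)\bar y(x)=O(1/k).$$

Give the first color to the vertices of $G$ that are inside $\mathcal C$ or in $\Gamma_\tau$. Their weight is within $O(1/k)$ of the weight inside $\mathcal C$, which gives (a).

A bichromatic edge contains a point $x$ that is either at scaled distance exactly $\tau$ from $\Gamma$ or a crossing of $\mathcal C$ outside $\Gamma$. In both cases $x$ is within $R_j$ of a portal $p_j$ with $R_j=O(\bar y(x))$, and we assign that portal to the edge. Points of the first kind contribute $O(1/k)$ to~\eqref{eq:traffic}. For those of the second kind, $\sum w(x)y(x)$ is at most $\mu$ times the size of $\mathcal C$, which is also $O(1/k)$. This proves~\eqref{eq:traffic}.

By the minimax theorem, some distribution on cuts has $\mathbb E[c(e)]=O(l(e)/k)$ for every original edge $e$. Multiplicative weights finds one in polynomially many rounds. Indeed, averaging each queried traffic with the traffic $1/(|E|\,l(e))$ loses only a factor two and ensures $c(e)/l(e)=O(|E|/k)$ for every returned cut. Finally, fix a shortest path for each pair of points. If the pair is separated, assign it the portal of a bichromatic edge on that path. This gives (b). \qed

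\section{Covering a Cell}\label{sec:cover}

We now prove Lemma~\ref{lem:cover}. Call the groups \emph{colors}. Color $i$ needs $N_i$ walks from $s_i$ to $t_i$, covering a prescribed number of clients from an allowed set. We represent its walks by a directed multigraph whose arcs cost their distance. The net outflow must be $N_i$ at $s_i$, $-N_i$ at $t_i$, and zero elsewhere, and the clients of color $i$ must be weakly connected to $s_i$. By Euler's theorem, any such multigraph yields the required walks. An optimal solution has at most $F=n+\sum_iN_i$ arcs.

\subsection{Boundary Vectors}

A \emph{subproblem} is a set of points, each a client or a \emph{port}. The first subproblem has all clients of the cell and separate ports $s_i,t_i$ for each color. A subproblem with more than $20$ clients is split by Lemma~\ref{lem:chain}, with $k$ a sufficiently large $\Oe(1)$ multiple of $\log n$. Each child receives one side and, as new ports, a copy of every portal. The ports $s_i,t_i$ and the last portal of each cut are \emph{exact}. The other portals of a cut form a \emph{generation}.

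Let $k_g$ be the number of ports of generation $g$ in a subproblem, and let $\Phi=\sum_g\sqrt{k_g}$. We cycle through three weightings: weight $1$ on each client, weight $1$ on each exact port, and weight $1/\sqrt{k_g}$ on each port of generation $g$. The first makes the depth $O(\log n)$. The second keeps the number of exact ports at $\Oe(1)$. Under the third, a side with $k'_g$ ports of generation $g$ satisfies
$$\sum_g\sqrt{k'_g}\leq\Big(\sum_g\frac{k'_g}{\sqrt{k_g}}\Big)^{1/2}\Big(\sum_g\sqrt{k_g}\Big)^{1/2}\leq\sqrt{(0.9\Phi+1)\Phi}\leq0.95\Phi+1 .$$
Each cut adds at most $\sqrt{Ck}$ to $\Phi$. So $\Phi=O(\sqrt k)$ throughout, and every subproblem has $O(k)$ ports.

Consider a cut at depth $\ell$ with more than one portal. For $\mu\in\{2^a:a\in\mathbb Z\}$, let $q_j$ be the largest power of two that is at most
$$\min\{2^\ell F,\ \max\{1,\mu/R_j\}\},$$
and let $\hat q_j=\min\{q_{j-1},q_j\}$, with $\hat q_1=q_1$. By (c), consecutive $q_j$ differ by a factor $O(1)$. All radii are within a factor $2^{O(k)}$, so only $\Oe(k)$ different sequences $(q_j)$ arise as $\mu$ varies.

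A \emph{boundary vector} gives the net outflow of every color at every port. It is \emph{admissible} if its entries at exact ports are polynomially bounded and each generation has a $\mu$ for which two conditions hold: the entries at $p_j$ are multiples of $\hat q_j$, and the quotients by $\hat q_j$ have total absolute value $\Oe(k)$.

There are $2^{O(\sqrt{aL})}$ integer vectors of dimension $a\leq L$ and $\ell_1$-norm at most $L$. So a generation with $k_g\geq1$ allows $2^{\Oe(\sqrt{k_gk})}$ choices, including the choice of $(q_j)$. The number of admissible vectors is therefore
$$n^{\Oe(1)}\,2^{\Oe(\sqrt k\,\Phi)}=n^{\Oe(1)} .$$

\begin{lemma}\label{lem:quantize}
An optimal solution can be distributed down the recursion so that every boundary vector is admissible, while its expected cost grows by a factor at most $1+\eps$.
\end{lemma}
\begin{proof}
Work top-down. Route each arc between the two sides through its portal, and give one half to each child. This changes no outflow at an old port. Let $n_j$ arcs use $p_j$, and let $A=\sum_jn_jR_j$. By (b), $\mathbb E[A]$ is $O(1/k)$ times the current cost in the subproblem, and the rerouting costs at most $2A$.

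If $A=0$, there is only one portal or no arc crosses, and nothing more is needed. Otherwise choose $\mu$ with $A\leq\mu k<2A$. For each color and each $j<s$, add fewer than $q_j$ arcs from $p_j$ to $p_{j+1}$ in the first child, so that its total outflow at $p_1,\dots,p_j$ becomes a multiple of $q_j$. Add the reverse arcs in the second child. Arcs are added only if $q_j\leq\mu/R_j$, so by (c) they cost $\Oe(\mu k)=\Oe(A)$ in total.

For $j<s$, each entry at $p_j$ is now a multiple of $\hat q_j$ of absolute value at most $n_j+q_{j-1}+q_j$. Each child gains $\Oe(k2^\ell F)$ arcs over its parent. By induction, a subproblem at depth $\ell$ has $\Oe(k2^\ell F)$ arcs. This bounds the exact entries by a polynomial, and it gives
$$\sum_j\frac{n_j}{q_j}\leq\frac{2\sum_jn_j}{2^\ell F}+\frac{2A}{\mu}=\Oe(k).$$
So the new generation is admissible, and it stays so in all descendants. The expected cost grows by $(1+\Oe(1/k))^{O(\log n)}\leq1+\eps$.
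\end{proof}

\subsection{Proof of Lemma~\ref{lem:cover}}

To certify connectivity, a partial solution \emph{marks} some arcs and declares a set $U$ of (color, port) pairs \emph{active}. Marked arcs of a color may touch only clients of that color and ports active for it. Every client must be connected to an active port by marked arcs of its color. The marked arcs then induce a partition of $U$. In the solution of Lemma~\ref{lem:quantize}, we mark the arcs that descend from original arcs, keeping only a spanning forest of them in each leaf.

A state consists of an admissible boundary vector, the number of clients of each color, and $U$. There are polynomially many states, since $|U|=\Oe(\log n)$. For each state we store partial solutions with their partitions and costs, and prune them by Lemma~\ref{lem:rank}. The final requirement is that the marked graph be connected after all $s_i$ are identified, so pruning preserves the optimum.

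At an internal subproblem we try all pairs of stored solutions. The two copies of each portal must have opposite outflows and be active for the same colors, and every resulting component must contain an active port of the parent.

At a leaf we enumerate the colors of the at most $20$ clients. We add the $\Oe(k)$ marked arcs one at a time, in a table indexed by their number and their net outflows. This table has $2^{\Oe(k)}$ entries, and in each we prune the partitions of the clients and active pairs by Lemma~\ref{lem:rank}. A minimum-cost transshipment then supplies the unmarked arcs needed for the boundary vector.

At the root we require the prescribed outflows and loads, and that each $t_i$ be connected to $s_i$. The result is a cover that costs no more than the solution of Lemma~\ref{lem:quantize}. \qed

\section{Description of the Layout}\label{sec:layout}

\subsection{Zones}

Attach a dummy vertex to $r$ by an edge of length $\rho$, and regard it as a \emph{zone}. Each node of the following recursion is a connected set $X\subseteq V$ whose complement, including the dummy, is connected. We start from $X=V$. Node $X$ removes a zone $Z(X)\subseteq X$, and its children are the components of $X\setminus Z(X)$.

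Let $f(v)\leq2$ be the distance from $v\in X$ to the complement of $X$. Contract the complement to a root. The edges leaving $X$ are cyclically ordered around this root, and each ends in a connected component of an earlier zone. If $k$ such components are adjacent to $X$, planarity makes this sequence noncrossing, so it has at most $2k$ runs.

Subdivide each of these edges, and join the new vertices in a cycle around the root. Take the spanning tree formed by the edges at the root and a shortest-path forest for $f$. By $O(1)$ applications of Lemma~\ref{lem:lt}, we find $c_0=O(1)$ root paths such that each remaining component has at most a quarter of the vertices of $X$ and at most a quarter of the first vertices of runs. We call the parts of these paths in $X$ \emph{spines}. Along a spine, $f$ increases at unit rate.

A \emph{carving} is specified by a set of centers $p\in X$ with scales $s(p)$ and a number $\beta\leq1/2$. It draws a single $\theta\in[\beta^b,1]$ with
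$$\Pr[\theta\geq z]=\frac{\beta z^{-\eps}-\beta}{1-\beta},$$
and takes the ball of radius $\theta s(p)$ in $G[X]$ around each center $p$. The zone $Z(X)$ is the union of two carvings.
\begin{enumerate}
\item The centers are the first vertices of the spines, with $s(p)=\rho/4$ and $\beta=\beta_1=1/\log n$. Let $\sigma=\beta_1^b\rho/4$ be the least possible radius.
\item Here $s(p)=\rho f(p)/8$ and $\beta=\beta_2=1/\log(1/\sigma)$. Going along each spine, a vertex with $f\geq\sigma$ becomes a center unless it is within $\beta_2^bs(p)$ of the previous center $p$ along the spine.
\end{enumerate}
The centers are the \emph{portals} of the zone. Between consecutive centers of the second kind, $f$ grows by a factor $1+\beta_2^b\rho/8$. So a zone has at most $\kappa$ portals.

The zone contains the spines. Hence it has at most $c_0$ components, the complement of each child is connected, and the recursion has depth $O(\log n)$. The zone lies within $\rho/4$ of the spines, so we can fix $O(1/\rho)$ \emph{anchor} vertices such that every vertex of the zone is within $\rho$ of an anchor.

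Suppose a child is incident to an edge of some run. Then either the run meets one of the $c_0$ root paths, or its first vertex lies in the same remaining component as the child. So the child is adjacent to at most $k/2+c_0$ old zone components and $c_0$ new ones. By induction, $k\leq4c_0$ at every node.

An edge is \emph{cut} if its ends lie in different zones. At the first node that removes an end, some ball contains that end and not the other. We assign the edge the center and radius of that ball. Routing the edge through this portal adds at most twice the radius.

\begin{lemma}\label{lem:carve}
The expected radius assigned to an edge $e$, taken as $0$ if $e$ is not cut, is $O(\eps)l(e)$. The probability that $e$ is cut is at most $l(e)\cdot\plog$.
\end{lemma}
\begin{proof}
Condition on reaching a node that contains both ends of $e=uv$, and consider one carving. Let $\varphi(x)=\min_pd_{G[X]}(p,x)/s(p)$. Say $\varphi(u)\leq\varphi(v)$, and let $p$ attain the minimum for $u$. We use this $p$ if the carving cuts $e$. That happens only if $\varphi(u)\leq\theta<\varphi(u)+l(e)/s(p)$. The density of $\theta$ at $z\leq1$ is at most $(\eps/z)(\Pr[\theta\geq z]+2\beta)$. So the expected radius is at most
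$$\eps\,l(e)\big(\Pr[\theta\geq\varphi(u)]+2\beta\cdot\mathbf 1[\varphi(u)\leq1]\big).$$

If $\theta\geq\varphi(u)$, an end of $e$ is removed. Over the whole recursion, the first terms therefore sum to at most $2$ in expectation. For the first carving, the second terms sum to $O(\beta_1\log n)=O(1)$.

For the second carving, $\varphi(u)\leq1$ implies $d(u,p)\leq f(p)/8$, and so $f(u)\geq7f(p)/8\geq7\sigma/8$. Since $p$ is removed, $f(u)$ then drops by a factor of at least $7$. As $f(u)$ never increases, this happens $O(\log(1/\sigma))$ times for each end of $e$. These terms also sum to $O(1)$.

The last claim follows because every radius is at least $1/\plog$.
\end{proof}

\subsection{Hubs and Cells}

The zones \emph{at} $X$ are $Z(X)$ and the $O(1)$ earlier zones adjacent to $X$. The nodes at which a given zone occurs form a subtree. We put the portals of all zones at $X$ into $B(X)$.

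For a part $A$ of Lemma~\ref{lem:wcol}, consider the nodes $X$ such that $A$ is reachable from an anchor of a zone at $X$. For each maximal subtree of such nodes, create a hub located at a vertex of $A$ and put it into the bags of that subtree. Each bag receives $\Oe(1)$ hubs.

To form the cells of $X$, start with the clients in $Z(X)$ and the terminals in $B(X)$. While a set has $K>40C/\eps$ terminals, split it by Lemma~\ref{lem:chain} with weight $1$ on terminals and $k=\lfloor K/(40C)\rfloor$. Add the portals to both sides as new terminals, and to $B(X)$. Each side has at most $0.95K$ terminals. The final sets are the cells, and there are at most $\kappa$ cells and new terminals. Along a branch the numbers $1/K$ sum to $O(\eps)$. So routing a walk through these portals increases its expected length by a factor $1+O(\eps)$.

Finally, connect each node to its children by a balanced binary tree whose inner nodes copy its bag and own no cells. This gives a layout.

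\subsection{Proof of Lemma~\ref{lem:layout}}

Divide the optimal tours into $O(OPT/\lambda)$ segments of length at most $\lambda$, and add the trivial segment $r$ at both ends of each tour. For the $i$th segment of a tour, let $A_i$ be the earliest part within distance $\rho$ of one of its vertices, and let $v_i$ be such a vertex. Let $W_i$ be the part of the tour from $v_i$ to $v_{i+1}$, and let $A$ be the earlier of $A_i$ and $A_{i+1}$.

Take a vertex $v$ of $W_i$ and an anchor of its zone within distance $\rho$. From the anchor, go to $v$, follow $W_i$ to $v_i$ or $v_{i+1}$, and continue to $A$. This walk has length at most $2\lambda+2\rho$ and stays within $\rho$ of the two segments. So $A$ is reachable from the anchor. In the same way, $A_i$ is reachable from an anchor of the zone of $v_i$. Let $t_i$ be the hub of $A_i$ at the node of that zone.

If an edge joins $Z(X)$ to $Z(X')$ with $X'$ below $X$, then $Z(X)$ is at every node between them. Hence a single hub of $A$, namely $t_i$ or $t_{i+1}$, is in the bags of the nodes of all zones that $W_i$ visits. We use it as the label of the walk that goes from $t_i$ to $v_i$, along $W_i$, and on to $t_{i+1}$. The two ends share a bag, and they and all clients of $W_i$ are within $3\lambda$ of the label. The added paths cost $O(\rho)$ per segment, or $O(\eps)OPT$ in total.

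By Lemma~\ref{lem:carve}, the tours traverse at most $h\cdot OPT$ cut edges in expectation, for some $h\leq\plog$. After every $h$th cut edge of one of our walks, visit its label and start a new walk there. In expectation this adds at most $OPT$ walks, each at cost at most $6\lambda$. Each walk now visits at most $h+1$ zones.

Route each cut edge through its portal. This divides the walks into subwalks between terminals of some $B(X)$ that cover only clients of $Z(X)$. Shortcut these to their clients and route them through the portals of the cell construction. The walks are now legs, and the expected cost has grown by a factor $1+O(\eps)$.

If a leg has three pieces with the same cell and ends, concatenate them into one piece. This preserves connectivity and degree parities, so the pieces can be reordered into a leg. After all such merges, each leg has at most $\kappa(h+1)$ pieces. Last, return to the depot after every $J$ legs. In expectation this adds $O(\eps)OPT$ tours, each at cost at most $2$. \qed

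\section{Converting Between Tours and Plans}\label{sec:plans}

\subsection{Assembling and Regrouping}

Two lemmas keep plans compact. The first limits how often a load is rounded, and the second limits how many values are in use.

\begin{lemma}\label{lem:assemble}
Each leg of Lemma~\ref{lem:layout} can be assembled from its pieces by a binary tree of concatenations of height at most $\kappa$. For each concatenation, the label and the three ends involved lie in a common enlarged bag.
\end{lemma}
\begin{proof}
Call a sequence of consecutive pieces \emph{good} if its two ends share an enlarged bag. We first divide any sequence into $O(\log\log n)$ good ones.

Take nodes $x,x'$ whose bags contain its ends. From a node we can reach any ancestor in $O(\log\log n)$ jumps, each time jumping to the node of highest rank that remains on the way. That node is seen, and the ranks reached strictly decrease. So the tree path from $x$ to $x'$ has a subsequence $x=x_0,\dots,x_s=x'$, with $s=O(\log\log n)$, in which one of any two consecutive nodes sees the other. The ends of a piece share a bag. Therefore a sequence of pieces from a terminal of $B(x_{j-1})$ to one of $B(x')$ passes a terminal of $B(x_j)$. Cutting there, for $j=1,\dots,s$ in turn, gives the division.

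Now take a good sequence of $h\geq2$ pieces, such as a leg. Halve it, divide each half into good sequences, and assemble those recursively. Let $y_0,\dots,y_s$ be the resulting breakpoints. Root the tree at a node whose enlarged bag contains $y_0$ and $y_s$. Choose the inner breakpoint $y_i$ whose topmost enlarged bag is deepest. That bag also contains $y_{i-1}$ and $y_{i+1}$, so we can concatenate at $y_i$ and repeat. The label shares a bag with each of these three terminals, so all four lie in a common enlarged bag. The total height is $O(\log h\log\log n)$.
\end{proof}

Let $H$ be this bound on the height, and set $\gamma=\eps^2/(10(H+1))$.

\begin{lemma}\label{lem:regroup}
Let $x_1\geq\dots\geq x_N$ be values and let $0<\eta\leq\gamma$. There are numbers $x'_i\geq x_i$ and $\nu_i\leq(1+\gamma)^2x_i$, each zero or a power of $1+\gamma$, and an assignment of the indices greater than $\eta N$ to positions $1,\dots,N$, such that:
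\begin{itemize}
\item position $i$ receives at most three indices, whose numbers $x'$ sum to at most $\nu_i$;
\item all but $3\gamma N$ positions receive exactly one index;
\item every $x'_i$ is at most $x_1$, and the $x'_i$ and $\nu_i$ take $O(\gamma^{-3}\log(1/\eta))$ distinct values.
\end{itemize}
\end{lemma}
\begin{proof}
For $i\leq\eta N$ put $x'_i=x_1$. Divide the other indices into consecutive blocks, where a block starting at $s$ has $\max\{1,\lfloor\gamma s\rfloor\}$ indices, except that the last may be shorter. There are $O(\gamma^{-1}\log(1/\eta))$ blocks. In a block with first value $M$, index $i$ is \emph{low} if $x_i<\gamma M$ and \emph{high} otherwise. For a high index put $x'_i=x_i$ and assign it to its own position. For a low index let $x'_i$ be the largest value that is at most $\gamma M$.

List the low indices in order, and let $g=\lfloor\gamma N\rfloor$. Assign each index $i$ among the first $g$ of them to position $\lfloor i/2\rfloor$. Assign each later one to the position of the low index $g$ places before it. A block with a low index has between $2$ and $g$ indices, so in both cases the position precedes the block.

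Let $M_i\leq x_i$ be the first value of the first block that starts after $i$, or $0$ if there is none. Each low index received by position $i$ has $x'\leq\gamma M_i$. A high position receives at most two of them, and we put $\nu_i=(1+\gamma)^2x_i$. Any other position receives at most three, and we put $\nu_i=M_i$. At most $\eta N+2g$ positions fail to receive exactly one index, and each block contributes $O(\gamma^{-2})$ values.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:exists} and~\ref{lem:realize}}

\begin{proof}[Proof of Lemma~\ref{lem:exists}]
Start from the solution of Lemma~\ref{lem:layout}, and let $L$ be its number of legs. Note that $\mathbb E[\rho L]=O(\eps)OPT$.

\emph{Checkpoints.} Give each vehicle a counter, initially $0$, that increases by the load of each leg. We maintain that the counter plus the load of the remaining legs is at most $Q$. For $i=1,\dots,J$ and each hub $t$, consider the vehicles whose leg number $i$ ends at $t$. Those with no further leg raise their counter to $Q$. Sort the other $N$ by nonincreasing counter.

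If $N\geq J$, divide them into batches of $g=\lfloor N/J\rfloor$. The first $g$ raise their counters to $Q$ and return to the depot. The vehicle in place $j+g$ raises its counter to the maximum of its batch and takes over the remaining legs of the vehicle in place $j$. This preserves the invariant. The remaining legs of the last $g$ vehicles go to new vehicles with counter $0$. Legs keep their numbers.

Each pair $(t,i)$ now has at most $2J+2$ counter values, and these define the checkpoints. Each leg becomes a step whose credit is at least its load, so~\eqref{eq:credit} holds. We added at most $L/J\leq\rho L$ vehicles, each at cost at most $2$. The first two terms of the fee are therefore $O(\eps)OPT$ in expectation.

\emph{Objects.} Take the trees of Lemma~\ref{lem:assemble}, and process their vertices by height $j=0,\dots,H$. For a piece, let $x$ be the least value that is at least its load. For a concatenation, let $x$ be the least value that is at least the sum of the numbers $\nu$ of its two children. Apply Lemma~\ref{lem:regroup} to each set of vertices with the same height, label, and ends $p,q$, over all legs.

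Each vertex is first produced, by a slot or a join, in round $2j$ with value $x'$. The assigned objects are moved to one node at which their types are available. There, one join for each position $i$ produces an object of round $2j+1$ and value $\nu_i$. This object is moved to the node where the parent of vertex $i$ is produced, or where its leg is used as a step. All moves are legal, since the nodes at which a type is available form a subtree.

By induction, $\nu$ at height $j$ is at most $(1+\gamma)^{3(j+1)}\leq1+\eps^2$ times the load of the original subwalk. So the steps are legal. A concatenation has length zero. A regrouping join has length at most $d(p,q)$, and zero if it has one input. The subwalks of one height are disjoint, and each with ends $p,q$ has length at least $d(p,q)$. Thus the joins add at most a fraction $3\gamma(H+1)\leq\eps$ to the length.

The total number of operations is at most $L\cdot\plog$, for a bound independent of $\eta$. Choose $\eta=1/\plog$, at most $\gamma$, so that $\eta$ times this bound is at most $\rho L$. Only the unassigned objects are left unconsumed, so the type imbalance is at most $\rho L$. Each choice of label, ends, and round uses at most $\kappa$ values. Hence each node has at most $\kappa$ kinds of operations.

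\emph{Multiplicities.} Round each multiplicity to $\lceil\log_2(1/\eta)\rceil+1$ significant digits, upward for slots and downward otherwise. Replace the deleted steps by empty ones, and give each added slot a shortest path covering nothing as its piece. At most $\rho L$ operations change, and each adds $O(1)$ to the length and the fee. Every slot has its own piece, of load at most its value, so the pieces form covers. The plan is compact and has the claimed length and fee.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:realize}]
\emph{Filling the slots.} We arrange the pieces into \emph{items}. An item has at most $b$ pieces, all with one label, and a list of \emph{options} for placing them in slots. In a class with $N<b^2$ slots, each piece is an item whose only option is its own slot.

Consider a larger class, with ends $p,q$ and group size $g$. Turn all pieces of the first group, and the $g/b$ most loaded pieces of each other group, into loops at $p$ by adding a shortest path. In each group after the first, deal the remaining pieces in order of nonincreasing load, round-robin, into $g/b$ items. Each item has $b-1$ pieces. Its load is at most $b/g$ times that of the group, since each piece is no heavier than the average of the preceding round, counting the loops as the initial round.

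Add a shortest $p$--$q$ path to each such item, and give it $b$ slots of the \emph{preceding} group. Its options are the $b$ cyclic shifts of its walks over these slots. Under a uniformly random option, each of these slots has expected load at most the average value of the item's group, which is at most its own value. Fill the unused slots with shortest paths. Each loop is an item that may be attached to any slot of the class. Choose that slot with probability proportional to its unused value, or arbitrarily if none is unused.

The total load of the class is at most its total value, so every slot has expected load at most its value. We added at most $6N/b$ paths of length $d(p,q)$. Whatever options are chosen, the length has grown by a factor at most $1+6\eps$.

\emph{Vehicles.} Let $I$ be the total type imbalance and $S$ the number of steps. Ignore the moves, and perform the joins in order of rounds, followed by the steps. Replace missing objects by shortest paths, and set aside the objects that are left over. This concerns at most $I$ objects. Every object has expected load at most its value.

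The steps form an acyclic graph on the checkpoints. It decomposes into $m$ paths, where $2m$ is the checkpoint imbalance. Connect each path to $r$ at both ends and call it a \emph{vehicle}. The credits of a vehicle sum to at most $Q$.

To \emph{pool} a walk with label $t$ means to turn it into a closed walk through $t$ and its clients. If the walk belongs to a step, the vehicle travels directly between the two hubs instead. This costs $O(\lambda)$. Pool the objects that were set aside, and let $D_t$ be the expected load of those with label $t$.

\emph{Removing the expected overload.} Let $\bar x_s$ be the expected load of step $s$. Take a variable $z_s\in[0,1]$ for each step with $\bar x_s>0$. Take a variable $y_{T,t}\geq0$ whenever vehicle $T$ has a step labeled $t$, in which case $T$ visits $t$. Minimize $\sum_sz_s$ subject to
\begin{align*}
\textstyle\sum_{s\in T}(1-z_s)\bar x_s+\sum_ty_{T,t}&\leq Q&&\text{for each vehicle }T,\\
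\textstyle D_t+\sum_{s\text{ labeled }t}z_s\bar x_s&\leq\textstyle\sum_Ty_{T,t}&&\text{for each hub }t.
\end{align*}
Setting $z_s=\eps^2$ makes $(1-z_s)\bar x_s$ at most the credit of $s$. Letting $y_{T,t}$ be the unused credit of $T$ with label $t$ then gives a feasible solution, by~\eqref{eq:credit}. So the optimum is at most $\eps^2S$.

Take an optimal basic solution. The number of variables strictly between their bounds is at most $m$ plus the number of hub constraints that contain such a variable. Each of those constraints contains a positive $y_{T,t}$. Hence at most $m$ of the $z_s$ are fractional. Pool every step with $z_s>0$, adding $(1-z_s)\bar x_s$ to the corresponding $y_{T,t}$. In all, at most $M=I+\eps^2S+m$ walks are pooled.

\emph{Choosing the options.} Fix the set of pooled walks, and let the option probabilities and $y$ vary. Keep the $m$ vehicle constraints, and the constraints of the at most $M$ hubs that have a pooled walk. These are linear, and our current point satisfies them. Each item adds one equation. So in a basic solution, at most $m+M$ items use more than one option.

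Give each of these fractional items an arbitrary option. From each of its pieces, cut out the part between the first and last client, replace it by a shortest path, and pool it. This costs $O(b\lambda)$ per item.

\emph{Emptying the pools.} Every vehicle now has an integer load. It has room, for all $t$ simultaneously, for $y_{T,t}$ plus the expected load that fractional items labeled $t$ placed on its unpooled steps. Summed over vehicles, these amounts are at least the number of clients pooled at $t$. So the transportation problem from pools to the vehicles that visit their hubs is feasible. It has an integral solution whose support is a forest. There are at most $m+2M$ nonempty pools, so the forest has $O(M)$ edges.

Concatenate the walks of each pool. Cut the result into consecutive parts with the assigned numbers of clients, and attach each part to its vehicle at the hub, at cost at most $6\lambda$. Every client is now covered, and every vehicle has load at most $Q$.

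Beyond $1+6\eps$ times the length of the plan, we paid $O(I+b\lambda M)$. Since $b\lambda=\eps\delta$, this is $O(I+\eps\lambda S+\eps\delta m)$, which is at most a constant times the fee.
\end{proof}

\end{document}
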